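\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Entropy and Sharp Strichartz Estimates]{Entropy and Sharp Strichartz Estimates in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every dimension $d$ we prove that Gaussians are the only maximizers of the $L^2\to L^q_tL^p_x$ Strichartz estimate for the Schr\"odinger equation on an interval of exponents $2<p<p_d$. Global maximality of Gaussians was previously known for three triples $(p,q,d)$, all with even exponents and $d\le 2$. We deduce a sharp entropic Strichartz inequality, and we extend each of the three known cases to an open interval of exponents. Finally, in dimension five we find an interval of exponents on which Gaussians are stable local maximizers but not global ones.
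\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge1$ and let $2<p<\infty$, $2\le q<\infty$ be related by
\[
\frac dp+\frac2q=\frac d2 .
\]
Throughout, $q$ is determined by $p$ and $d$ in this way. We are concerned with the best constant and the maximizers in the Strichartz estimate
\begin{equation}\label{St}
\|e^{it\Delta}f\|_{L^q_tL^p_x(\R\times\R^d)}\le C\|f\|_{L^2(\R^d)}
\end{equation}
(see \cite{St,KT}). By a \emph{Gaussian} we mean a function $Ae^{-B|x|^2+v\cdot x}$ with $A\in\C\setminus\{0\}$, $\re B>0$ and $v\in\C^d$. Hundertmark and Zharnitsky \cite{HZ} for $p=q$, and Gon\c{c}alves \cite{Go} in general, proposed the following.

\begin{conjecture}\label{conj}
The maximizers of \eqref{St} are exactly the Gaussians.
\end{conjecture}

\noindent{\bf Remark.} All Gaussians give the same ratio in \eqref{St}, namely
\[
C(p,d)=\big(p^{-1/2p}\,2^{1/p-1/4}\big)^d .
\]

The conjecture holds for $(p,q,d)=(6,6,1)$ and $(4,4,2)$ by Foschi \cite{Fo} and Hundertmark and Zharnitsky \cite{HZ}, and for $(4,8,1)$ by Carneiro \cite{Ca} and Bennett, Bez, Carbery and Hundertmark \cite{BBCH}. Gon\c{c}alves \cite{Go} recast it as an inequality for Hermite expansions and recovered these three cases. Each of these proofs expands the norm as a multilinear form, which requires $p$ to be an even integer dividing $q$. Shao \cite{Sh} proved that maximizers exist whenever $q>2$.

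For other exponents the known information on Gaussians is local. They are critical points \cite{CQ}, and they are local maximizers when $p=q$ \cite{GN}. Recently Gon\c{c}alves, Negro and Oliveira e Silva \cite{GNO} found the thresholds
\[
\rho_1=10,\quad\rho_2=6,\quad\rho_3=4\sqrt7-6,\quad\rho_4=2\sqrt{15}-4,\quad\rho_5=10/3 .
\]
They proved that Gaussians are stable local maximizers if $d\le5$ and $p<\rho_d$, or if $d\ge6$, and that they are not local maximizers if $d\le 4$ and $p>\rho_d$. So Conjecture \ref{conj} is false as stated. They left open whether it holds in the stable range. To our knowledge it had not been proved for any $p>2$ in dimension $d\ge3$, nor for any non-even $p$ in any dimension.

In this paper we: $(i)$ prove Conjecture \ref{conj} on an interval $2<p<p_d$ in every dimension (Theorem \ref{main}); $(ii)$ prove it near each of the three even cases (Theorem \ref{near}); $(iii)$ disprove it on a part of the stable range (Theorem \ref{five}). We do not settle the case $p=q$, $d\ge3$.

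\section{Main Results}

Our method is to study the second variation at an unknown maximizer, in the directions obtained by complexifying translations and modulations, after normalizing a center of mass. This strategy is borrowed from the work of Frank and Lieb \cite{FL} on the Hardy--Littlewood--Sobolev inequality, and the normalization goes back to Hersch \cite{He}. Here the center of mass is taken in the time variable.

\subsection{Exponents Close to Two}

\begin{theorem}\label{main}
For every $d\ge1$ there is $p_d\in(2,2+2/d]$ such that, for $2<p<p_d$ and all $f\in L^2(\R^d)$,
\begin{equation}\label{sharp}
\|e^{it\Delta}f\|_{L^q_tL^p_x}\le\big(p^{-1/2p}\,2^{1/p-1/4}\big)^d\,\|f\|_{L^2}.
\end{equation}
Equality holds if and only if $f$ is zero or a Gaussian.
\end{theorem}

At $p=2$ every function is a maximizer. The meaningful limit of \eqref{sharp} is that of its $q$-th power. Write $S(n)=-\int n\log n$ for the entropy of a probability density $n$, and let
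\[
\Sigma=\{f\in L^2(\R^d):\ |x|f,\ |\nabla f|\in L^2(\R^d)\}.
\]

\begin{corollary}\label{entropic}
If $f\in\Sigma$ and $\|f\|_2=1$, then
\[
\int_\R\exp\Big(-\frac2d\,S\big(|e^{it\Delta}f|^2\big)\Big)\dd t\le\frac1{2e},
\]
with equality for Gaussians.
\end{corollary}

\noindent{\bf Remarks.}
\begin{enumerate}
\item By \cite[Corollary 2]{Go}, Theorem \ref{main} also proves the Hermite inequality formulated there for $2<p<p_d$.
\item The proof uses compactness and does not give a numerical value for $p_d$. Its main point is a bound for maximizers in $\Sigma$ that is uniform as $p\to2$. The spectral gap computed in \cite{GNO} tends to zero in this limit, so we also need a separate local argument.
\end{enumerate}

\subsection{Exponents Close to the Even Cases}
The next result is softer. It combines compactness with the spectral gap of \cite{GNO}.

\begin{theorem}\label{near}
There is $\eta>0$ such that the conclusions of Theorem \ref{main} hold whenever $(p_0,d)\in\{(4,1),(6,1),(4,2)\}$ and $|p-p_0|<\eta$.
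\end{theorem}

\begin{corollary}\label{stable}
For $(p,d)$ as in Theorem \ref{main} or Theorem \ref{near} there is $c>0$ such that, for all $f\in L^2(\R^d)$,
\[
\|e^{it\Delta}f\|^2_{L^q_tL^p_x}\le C(p,d)^2\|f\|_2^2-c\inf_{G\ \mathrm{Gaussian}}\|f-G\|_2^2 .
\]
\end{corollary}

\subsection{Laguerre Polynomials and Dimension Five}
After \cite{GNO}, the natural repair of Conjecture \ref{conj} is to restrict it to the exponents for which Gaussians are stable local maximizers. This is also false.

\begin{theorem}\label{five}
Let $d=5$. For $(p,q)=(10/3,2)$, Gaussians are not local maximizers of \eqref{St}. Moreover, there is $\eta>0$ such that for $10/3-\eta<p<10/3$ they are stable local maximizers but not global maximizers.
\end{theorem}

\noindent{\bf Remark.} The first assertion decides, for $d=5$, the threshold case left open in \cite[Remark 1.3(c)]{GNO}.

\section{Proofs for the Main Results}

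Let
\[
N=\tfrac12(-\Delta+|x|^2-d),\qquad U_t=e^{-itN},\qquad g(x)=\pi^{-d/4}e^{-|x|^2/2}.
\]
The operator $N$ has eigenvalue $m$ on the Hermite functions of degree $m$, and $U_{\pi/2}f=\widehat f$ is the unitary Fourier transform. By Mehler's formula the kernel of $U_t$ has modulus $|2\pi\sin t|^{-d/2}$. Integrals over $\T=\R/2\pi\mathbb Z$ are taken with respect to the \emph{normalized} measure. The lens transform
\begin{equation}\label{lens}
|U_tf(x)|=(\cos t)^{-d/2}\,\big|e^{i(\tan t)\Delta/2}f(x/\cos t)\big|,\qquad|t|<\pi/2,
\end{equation}
gives the following form of \cite[Theorem 1]{Go}:
\begin{equation}\label{F}
\|e^{it\Delta}f\|^q_{L^q_tL^p_x}=\frac\pi2F(f),\qquad F(f):=\int_\T\|U_tf\|_p^q\dd t .
\end{equation}
The functional $F$ is invariant under constant phases, translations, modulations, unitary dilations, $e^{is\Delta}$ and $U_s$, and hence under multiplication by $e^{is|x|^2}$. We call compositions of these maps \emph{symmetries}. They act transitively on the Gaussians of norm one. Constants $C$ depend only on $d$ unless otherwise indicated.

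We use three known results.

\smallskip
\noindent{\bf (A)} (Profile decomposition; \cite{BV}, see \cite[Theorem 1.4]{Sh}.) A bounded sequence in $L^2$ has a subsequence that can be written, for each $J$, as $\sum_{j\le J}\sigma_k^j\phi^j+e_k^J$. Here $\phi^j\in L^2$, each $\sigma_k^j$ is composed of a translation, a modulation, a dilation and some $e^{is\Delta}$, and
\[
\lim_{J\to\infty}\limsup_{k\to\infty}\|e^{it\Delta}e_k^J\|_{L^{2+4/d}(\R^{1+d})}=0 .
\]

\noindent{\bf (B)} (\cite[Corollary 1.8 and Section 3]{Sh}.) If $q>2$, then \eqref{St} has a maximizer, and normalized maximizing sequences are precompact in $L^2$ modulo symmetries.

\smallskip
\noindent{\bf (C)} (Entropic uncertainty principle; \cite{Be}.) If $f\in\Sigma$ and $\|f\|_2=1$, then
\[
S(|f|^2)+S(|\widehat f|^2)\ge d\log(\pi e).
\]
Equality forces $f$ to be the exponential of a quadratic polynomial. For this last fact see \cite{OP}; a proof in the class $\Sigma$ is included in the Appendix.

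\subsection{The Part on Exponents Close to Two}

We begin with two lemmas on the linear flow. For a weight $V\ge0$ on $\T\times\R^d$, define the operator $K_V$ on $L^2(\R^d)$ by
\[
\langle K_Vh,h\rangle=\int_\T\int_{\R^d}V\,|U_th|^2\dd x\dd t .
\]

\begin{lemma}\label{weights}
\begin{enumerate}
\item[(a)] If $q>2$, then $\|K_V\|\le C_p\|V\|_{L_t^{(q/2)'}L_x^{(p/2)'}}$, and $K_V$ is compact when this norm is finite. The bound also holds for $(p,q,d)=(\infty,4,1)$.
\item[(b)] Let $B_k\subset\T\times\R^d$ be measurable. Suppose that each time slice of $B_k$ has measure at most $M$ and meets each unit ball in measure at most $\ep_k$, where $\ep_k\to0$. Then $\|K_{\mathbf 1_{B_k}}\|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound follows from H\"older's inequality and \eqref{St}, which is also valid for $(\infty,4,1)$. By density and domination, it suffices to prove compactness when $V=\chi(x)$ is the indicator of a ball. Then $K_V=A^*A$ with $Ah=\chi U_th$, and $AA^*$ has the operator-valued kernel $\chi U_{t-s}\chi$. The part where $|\sin(t-s)|\ge\tau$ is Hilbert--Schmidt by Mehler's formula. The rest has norm $O(\tau)$ by Schur's test.

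(b) Split $\T$ into four arcs and translate in time, so that $|t|\le\pi/4$ on $B_k$. There \eqref{lens} distorts time and space by bounded factors. It therefore suffices to show that $\iint_{B_k}|e^{it\Delta}h_k|^2\to0$ for every bounded sequence $h_k$ in $L^2$, when $B_k\subset[-1,1]\times\R^d$ satisfies the same hypotheses. Note that
\begin{equation}\label{holderB}
\iint_{B_k}|v|^2\le(2M)^{2/(d+2)}\|v\|^2_{L^{2+4/d}} .
\end{equation}
By (A) and \eqref{holderB} we may assume that $h_k=\sigma_k\phi$ is a single profile. Then
\[
|e^{it\Delta}h_k(x)|=\lambda_k^{-d/2}\,v\Big(\frac{t-t_k}{\lambda_k^2},\frac{x-x_k-2t\xi_k}{\lambda_k}\Big),\qquad v=|e^{it\Delta}\phi|\in L^{2+4/d}.
\]
This change of variables preserves the $L^{2+4/d}$ norm. By \eqref{holderB} again, we may replace $v$ by a bounded function of compact support. The integral is then at most $C_v\lambda_k^{-d}$ times the measure of the part of $B_k$ in a tube of duration $O(\lambda_k^2)$ and radius $O(\lambda_k)$. This is at most
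\[
C_v\min\big\{\lambda_k^2,\ M\lambda_k^{-d},\ \ep_k(1+\lambda_k^{-d})\big\},
\]
which tends to zero for every choice of $\lambda_k$.
\end{proof}

For $\|f\|_2=1$ we write
\[
u=U_tf,\qquad\rho=|u|,\qquad n=|u|^2,\qquad E=\tfrac12\big(\|xf\|_2^2+\|\nabla f\|_2^2\big)\ge\tfrac d2 .
\]
Let $D_j=-i\partial_j$ and $\mathcal X=\{x_1,\dots,x_d,D_1,\dots,D_d\}$. For $f\in\Sigma$,
\begin{equation}\label{rot}
U_tx_jf=(x_j\cos t-D_j\sin t)u,\qquad U_tD_jf=(D_j\cos t+x_j\sin t)u .
\end{equation}
Hence $\sum_{X\in\mathcal X}|U_tXf|^2=|x|^2n+|\nabla u|^2\ge|\nabla\rho|^2$, and so
\begin{equation}\label{KV}
\int_\T\int V|\nabla\rho|^2\le2E\,\|K_V\| .
\end{equation}
For one particular weight there is a much better bound. It is a periodic version of the interaction Morawetz estimate \cite{CKSTT,PV}. Put $\langle x\rangle=(1+|x|^2)^{1/2}$.

\begin{lemma}\label{morawetz}
Let $f\in\Sigma$, $\|f\|_2=1$, and $m(t,\cdot)=n(t,\cdot)*\langle\cdot\rangle^{-3}$. Then
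\[
\int_\T\int m\,|\nabla\rho|^2\le C\sqrt E .
\]
\end{lemma}

\begin{proof}
Let $z=(x,y)\in\R^{2d}$, $W=u(t,x)u(t,y)$ and $a(z)=\langle x-y\rangle$. For Schwartz $f$ the virial identity reads
\[
\frac{\mathrm d^2}{\mathrm dt^2}\int a|W|^2=\int\nabla^2a(\nabla W,\nabla\overline W)-\int\Big(\tfrac14\Delta^2a+z\cdot\nabla a\Big)|W|^2 .
\]
The left side has mean zero on $\T$. Also $|\Delta^2a|\le C$, $z\cdot\nabla a\le|x|+|y|$, and the Hessian of $\langle x\rangle$ is at least $\langle x\rangle^{-3}I$. Therefore
\[
\int_\T\int\langle x-y\rangle^{-3}\,|(\nabla_x-\nabla_y)W|^2\le C\sqrt E .
\]
This extends to $f\in\Sigma$ by density. Replacing $W$ by $|W|$ decreases the left side, and
\[
\big|(\nabla_x-\nabla_y)|W|\big|^2=n(y)|\nabla\rho(x)|^2+n(x)|\nabla\rho(y)|^2-\tfrac12\nabla n(x)\cdot\nabla n(y).
\]
After two integrations by parts, the last term contributes $O(1)$.
\end{proof}

For the rest of this subsection let
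\[
p=2+2\delta,\qquad\theta=d\delta\in(0,1),\qquad\text{so that}\quad q/p=2/\theta .
\]
For $\|f\|_2=1$ define
\begin{gather*}
Z(t)=\int n^{1+\delta}\dd x,\qquad\Phi=Z^{2/\theta}=\|u\|_p^q,\qquad\Lambda=\int_\T\Phi,\qquad w=\Phi/\Lambda,\\
\Psi(t)=\int n^{1+2/d}\dd x .
\end{gather*}
The case $p=q$ of \eqref{St} gives $\int_\T\Psi\le C$. If $f$ is a maximizer, then
\begin{equation}\label{lower}
\Lambda\ge F(g)=\pi^{-1}(1+\delta)^{-1/\delta}\ge(\pi e)^{-1},
\end{equation}
and $f$ satisfies the Euler--Lagrange equation
\begin{equation}\label{EL}
f=\int_\T\frac wZ\,U_t^*\big(|u|^{2\delta}u\big)\dd t .
\end{equation}

\begin{lemma}\label{normalize}
Every maximizer belongs to $\Sigma$. After applying a symmetry and multiplying by a constant, it satisfies
\begin{equation}\label{balanced}
\|f\|_2=1,\qquad\int_\T w(t)e^{2it}\dd t=0,\qquad\langle Xf,f\rangle=0\quad(X\in\mathcal X).
\end{equation}
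\end{lemma}

\begin{proof}
Let $\|f\|_2=1$, $X\in\mathcal X$ and $h_s=e^{isX}f-f$. At each time, $|U_te^{isX}f|$ is a translate of $|u|$ by at most $|s|$. So $e^{isX}f$ satisfies \eqref{EL} with the same $w$ and $Z$. Subtract the two equations and pair with $h_s$. This gives
\[
\|h_s\|_2^2\le(p-1)\big\langle(K_V+K_{V_s})h_s,h_s\big\rangle,
\]
where $V=wn^\delta/Z\in L_t^{(q/2)'}L_x^{(p/2)'}$ and $V_s$ is the corresponding translate. By Lemma \ref{weights}(a), $K_V$ is compact and $K_{V_s}\to K_V$ in norm as $s\to0$. Hence there is a projection $\Pi$ onto finitely many Hermite functions such that, for small $s$,
\[
\|h_s\|_2^2\le\tfrac12\|h_s\|_2^2+C_f\|\Pi h_s\|_2^2 .
\]
Since $\|\Pi h_s\|_2=O(|s|)$, we get $\|h_s\|_2=O(|s|)$, so $Xf\in L^2$.

The function $w$ has period $\pi$, so $w\dd t$ defines an atomless probability measure in the variable $e^{2it}$. The symmetry $U_s$ rotates this measure. By \eqref{lens}, a dilation pushes it forward under $\tan t\mapsto\lambda\tan t$. These maps generate the M\"obius group of the disc. By Hersch's lemma \cite{He}, an atomless probability measure on the circle has a M\"obius image with barycenter zero. A translation and a modulation, which do not change $w$, then give the last condition.
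\end{proof}

We call a maximizer \emph{balanced} if it satisfies \eqref{balanced}. Put $b=\im(\nabla u/u)$ where $u\ne0$ and $b=0$ elsewhere, so that $|\nabla u|^2=|\nabla\rho|^2+n|b|^2$ almost everywhere. The following inequality is the core of the proof.

\begin{lemma}\label{second}
Let $f$ be a balanced maximizer and $\kappa=\int_\T w\int n|b|^2$. Then
\begin{equation}\label{key}
E+\frac{1-\theta}\theta\,\kappa\le\pi e^2\int_\T\int\Phi^{1/2}n^{1/d}|\nabla\rho|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbb E_t$ denote expectation with respect to $|u|^p\dd x/Z$, and let $\mathbb E=\int_\T w\,\mathbb E_t\dd t$. The functional $\Lambda\|\cdot\|_2^q-F$ is nonnegative and vanishes at $f$. It is of class $C^2$, because $q>p>2$. Let $\re\langle h,f\rangle=0$ and write $U_th/u=\alpha+i\beta$ where $u\neq0$. The second derivative of the functional at $f$ in the direction $h$ is $q\Lambda Q(h)$, where
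\[
Q(h)=\|h\|_2^2-\mathbb E\big[(p-1)\alpha^2+\beta^2\big]-(q-p)\int_\T w\,(\mathbb E_t\alpha)^2\dd t\ \ge0 .
\]

Take $h=Xf$ with $X\in\mathcal X$. By \eqref{rot}, $\beta=\sin t\,\partial_j\rho/\rho$ if $X=x_j$, and $\beta=-\cos t\,\partial_j\rho/\rho$ if $X=D_j$. By Sobolev embedding $\rho\in L^{2p-2}$, so $\rho^p\in W^{1,1}$ and $\mathbb E_t\beta=0$. The curve $e^{isX}f$ consists of maximizers and has tangent $ih$ at $s=0$. Thus $Q(ih)=0$, that is,
\[
\|h\|_2^2=\mathbb E\big[(p-1)\beta^2+\alpha^2\big].
\]
On the other hand, $Q(h)\ge0$ and $q\ge p$ give $\|h\|_2^2\ge\mathbb E[(p-1)\alpha^2+\beta^2]$. It follows that $\mathbb E\alpha^2\le\mathbb E\beta^2$, and so $\|h\|_2^2\le p\,\mathbb E\beta^2$. Summing over $X$ we obtain
\begin{equation}\label{trace}
E\le\int_\T w\int\frac{(1+\delta)n^\delta}{Z}\,|\nabla\rho|^2 .
\end{equation}

By \eqref{rot}, $\|\nabla u(t)\|_2^2=E+\re(ce^{2it})$ for some $c\in\C$. Hence \eqref{balanced} yields
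\[
\int_\T w\int|\nabla\rho|^2=E-\kappa .
\]
The inequalities $1+\delta\le e^\theta$ and $s^\theta\le1-\theta+\theta s$ give
\[
\frac{(1+\delta)n^\delta}Z\le\big(e\,n^{1/d}\Phi^{-1/2}\big)^\theta\le1-\theta+\theta e\,n^{1/d}\Phi^{-1/2}.
\]
Insert the last two displays in \eqref{trace}, use \eqref{lower}, and divide by $\theta$.
\end{proof}

Next we show that $\Phi$ cannot concentrate in time as $\delta\to0$.

\begin{lemma}\label{time}
For each $\eta>0$ there are $C_\eta,\delta_\eta>0$ such that every balanced maximizer with $\delta<\delta_\eta$ satisfies $\Phi\le\eta\Psi+C_\eta$ on $\T$.
\end{lemma}

\begin{proof}
Let $A_M$ be the set of times at which $\int_{\{n>M^d\}}n\dd x\ge2/3$.

\noindent{\it Step 1.} Let $t\notin A_M$. Under the probability measure $n\dd x$, the function $n^{2/d}$ has mean $\Psi$, and it is at most $M^2$ on some set of probability $1/3$. Jensen's inequality on the complement of that set gives
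\[
\Phi\le\mu_\theta\big(M^2,\tfrac32\Psi\big),\qquad\mu_\theta(r,s):=\big(\tfrac13r^{\theta/2}+\tfrac23s^{\theta/2}\big)^{2/\theta}.
\]
For each $\ep>0$ we have $\mu_\theta(r,s)\le(s+r/\ep)\mu_\theta(\ep,1)$, and $\mu_\theta(\ep,1)\to\ep^{1/3}$ as $\theta\to0$. Thus, for $\delta$ small depending only on $\eta$ and $d$,
\begin{equation}\label{offA}
\Phi(t)\le\eta\Psi(t)+C_\eta M^2\qquad(M>0,\ t\notin A_M).
\end{equation}

\noindent{\it Step 2.} Let $t\in A_M$ and $s\in A_{M'}$. Consider the orthogonal projections
\[
P=U_t^*\mathbf 1_{\{n(t)>M^d\}}U_t,\qquad P'=U_s^*\mathbf 1_{\{n(s)>M'^d\}}U_s .
\]
The two sets have measures at most $M^{-d}$ and $M'^{-d}$. Bounding $\|PP'\|$ by the Hilbert--Schmidt norm, we find
\[
\tfrac43\le\|P+P'\|\le1+\|PP'\|\le1+\big(2\pi MM'|\sin(t-s)|\big)^{-d/2}.
\]
Hence $MM'|\sin(t-s)|<2$.

\noindent{\it Step 3.} Suppose that $t\in A_M$, and let $J=\{s:|\sin(t-s)|\ge1/2\}$. By Step 2, $J$ is disjoint from $A_{4/M}$. By \eqref{balanced}, $\int_\T w(s)\sin^2(t-s)\dd s=1/2$, so $\int_Jw\ge1/4$. Now \eqref{lower} and \eqref{offA}, with a parameter $\eta_0$, give
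\[
\frac1{4\pi e}\le\int_J\Phi\le C\eta_0+16\,C_{\eta_0}M^{-2}.
\]
This is false if we fix $\eta_0$ small and then $M=M_0$ large, both depending only on $d$. So $A_{M_0}$ is empty for small $\delta$, and \eqref{offA} with $M=M_0$ proves the lemma.
\end{proof}

\begin{lemma}\label{energy}
Let $f_k$ be balanced maximizers with $\delta_k\to0$. Then $E_k$ is bounded and $\kappa_k\to0$.
\end{lemma}

\begin{proof}
We omit the index $k$. We have $\|\Psi^{1/2}n^{1/d}\|_{L^2_tL^d_x}\le C$ and $\|n^{2/d}\|_{L^{1+d/2}_{t,x}}\le C$. Lemma \ref{weights}(a), applied with the exponent pairs $(\frac{2d}{d-1},4)$ and $(2+\frac4d,2+\frac4d)$, shows that
\begin{equation}\label{twoweights}
\|K_{\Psi^{1/2}n^{1/d}}\|+\|K_{n^{2/d}}\|\le C .
\end{equation}
Fix $\eta,\ep\in(0,1)$. By Lemma \ref{time}, for large $k$,
\[
\Phi^{1/2}n^{1/d}\le\eta^{1/2}\Psi^{1/2}n^{1/d}+C_\eta^{1/2}\big(\ep+\ep n^{2/d}+\ep^{-1}\mathbf 1_{\{n>\ep^d\}}\big).
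\]
Combining this with \eqref{key}, \eqref{KV} and \eqref{twoweights}, we get
\[
E+\frac{1-\theta}\theta\kappa\le C\big(\eta^{1/2}+C_\eta^{1/2}\ep\big)E+CC_\eta^{1/2}\ep^{-1}\iint_{\{n>\ep^d\}}|\nabla\rho|^2 .
\]
Choose $\eta$ and then $\ep$, depending only on $d$, so that the first term on the right is at most $E/2$. Then
\begin{equation}\label{bulk}
\frac E2+\frac{1-\theta}\theta\kappa\le C\iint_{\{n>\ep^d\}}|\nabla\rho|^2 .
\end{equation}

Suppose that $E\to\infty$ along a subsequence. By Lemma \ref{morawetz}, the region $\{m>E^{-1/4}\}$ contributes $O(E^{3/4})$ to the right side of \eqref{bulk}. There remains the set
\[
B=\{n>\ep^d,\ m\le E^{-1/4}\}.
\]
Its time slices have measure at most $\ep^{-d}$. If a unit ball contains a point $x$ of the slice at time $t$, then the integral of $n$ over that ball is at most $Cm(t,x)\le CE^{-1/4}$. So the slice meets the ball in measure at most $C\ep^{-d}E^{-1/4}$. By Lemma \ref{weights}(b) and \eqref{KV}, the set $B$ contributes $o(E)$. This contradicts \eqref{bulk}.

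Thus $E$ is bounded, and \eqref{bulk} then gives $\kappa=O(\theta)$.
\end{proof}

To pass to the limit we use the functions
\[
\ell_\delta(s)=\frac{s^\delta-1}\delta\quad(s\ge0),\qquad\Gamma_\delta(\zeta)=\zeta\,\ell_\delta(|\zeta|^2)\quad(\zeta\in\C).
\]
The space $\Sigma$ embeds compactly in $L^{2-2\sigma}\cap L^{2+2\sigma}$ for some $\sigma>0$. For small $\delta$ we have $|\Gamma_\delta(\zeta)|\le C(|\zeta|^{1-\sigma}+|\zeta|^{1+\sigma})$. So $\Gamma_\delta$ maps bounded sets of $\Sigma$ to bounded sets of $L^2$, uniformly in small $\delta$. Moreover, if $\delta_k\to0$ and $a_k$ is bounded in $\Sigma$, dominated convergence shows that
\begin{equation}\label{conv}
a_k\to a\ \text{ in }L^2\quad\Longrightarrow\quad\Gamma_{\delta_k}(a_k)\to a\log|a|^2\ \text{ in }L^2 .
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By (B), it suffices to show that all maximizers are Gaussians when $\delta$ is small. Suppose instead that there are non-Gaussian maximizers $f_k$ with $\delta_k\to0$. By Lemma \ref{normalize} we may take them balanced. Write $\Gamma_k=\Gamma_{\delta_k}$ and
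\[
z_k(t)=\frac{Z_k(t)-1}{\delta_k}=\langle\Gamma_k(u_k),u_k\rangle,\qquad z_k^0=\langle\Gamma_k(g),g\rangle .
\]
Note that $z_k^0\to z^0:=-\frac d2\log(\pi e)$.

\smallskip
\noindent{\it Step 1: the limit is a Gaussian.} By Lemma \ref{energy}, after passing to a subsequence, $f_k\to f$ strongly in $L^2$ and weakly in $\Sigma$. Let $u=U_tf$ and $n=|u|^2$. The functions $z_k$ are uniformly bounded, and $z_k(t)\to-S(n(t))$ by \eqref{conv}. Hence
\[
\Phi_k=(1+\delta_kz_k)^{2/(d\delta_k)}\longrightarrow\exp\big(-\tfrac2dS(n(t))\big),
\]
and $\Phi_k$ and $w_k$ are bounded above and below by positive constants. The currents $j_k=\im(\overline{u_k}\nabla u_k)=n_kb_k$ therefore satisfy
\[
\int_\T\|j_k\|_{L^1}^2\le\int_\T\int n_k|b_k|^2=O(\kappa_k)\to0 .
\]
They converge to $j=\im(\overline u\nabla u)$ in the sense of distributions. Since $j\in C(\T;L^1)$, it vanishes at all times. The continuity equation $\partial_tn+\operatorname{div}j=0$ now shows that $n$ does not depend on $t$. In particular $|\widehat f|=|f|$.

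Letting $k\to\infty$ in \eqref{lower}, we find $S(|f|^2)\le\frac d2\log(\pi e)$. So equality holds in (C), and $f$ is the exponential of a quadratic polynomial. Since $j=0$, we have $f=ce^{-(x-x_0)\cdot A(x-x_0)/2}$ with $x_0\in\R^d$ and $A$ real and positive definite. The relation $|\widehat f|=|f|$ forces $x_0=0$ and $A=I$. After a change of phase, $f_k\to g$.

\smallskip
\noindent{\it Step 2: orthogonality.} Let $\mathcal T$ be the complex span of $g,x_1g,\dots,x_dg,|x|^2g$. This space is invariant under $U_t$. Maximize $|\langle f_k,G\rangle|/\|G\|_2$ over $G=e^{-B|x|^2+v\cdot x}$, with $(B,v)$ in a small closed ball around $(\frac12,0)$. The maximum points tend to the center, so they are interior for large $k$. Apply the symmetry, close to the identity, that takes the optimal $G$ to a multiple of $g$, and adjust the phase. The first-order conditions give
\[
f_k=c_kg+h_k,\qquad0<c_k<1,\qquad h_k\perp\mathcal T .
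\]
The new $f_k$ need not be balanced. They are still non-Gaussian maximizers, they are bounded in $\Sigma$, and they tend to $g$ in $L^2$. Write
\[
f_k=g+\ep_k\phi_k,\qquad\|\phi_k\|_2=1,\qquad0<\ep_k\to0,\qquad v_k=U_t\phi_k .
\]
Since $\ep_k^2=2(1-c_k)$, the projection of $v_k(t)$ onto $\mathcal T$ is $-\frac12\ep_kg$. Along a subsequence, $\phi_k\rightharpoonup\phi$ weakly in $L^2$, with $\phi\perp\mathcal T$.

\smallskip
\noindent{\it Step 3: the equation for $\phi_k$.} The derivative of $s\ell_\delta(s)$ is $(1+\delta)\ell_\delta(s)+1$. With $a_\tau=(1-\tau)g+\tau u_k(t)$, this gives
\begin{align*}
\frac{z_k(t)-z_k^0}{\ep_k}&=2\re\int_0^1\big\langle(1+\delta_k)\Gamma_k(a_\tau)+a_\tau,\,v_k\big\rangle\dd\tau\\
&=2\re\langle g\log g^2+g,\,v_k\rangle+o(1).
\end{align*}
The error is uniform in $t$, by \eqref{conv} applied along arbitrary sequences $(t_k,\tau_k)$. Since $g\log g^2+g\in\mathcal T$, we conclude that $z_k=z_k^0+o(\ep_k)$ uniformly on $\T$. Consequently
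\[
\omega_k:=\Big(\frac{1+\delta_kz_k}{1+\delta_kz_k^0}\Big)^{\frac2{d\delta_k}-1}=1+o(\ep_k).
\]
The function $\omega_k$ is a constant multiple of $w_k/Z_k$. Since $f_k=\int_\T w_kU_t^*u_k\dd t$, equation \eqref{EL} can be written as
\[
\int_\T\omega_k\,U_t^*\big[\Gamma_k(u_k)-z_ku_k\big]\dd t=0 .
\]
The bracket is bounded in $L^2$. Also $\int_\T U_t^*[\Gamma_k(g)-z_k^0g]\dd t=0$, because $\int_\T U_t^*\dd t$ is the projection onto $g$. Subtracting and dividing by $\ep_k$, we obtain
\begin{equation}\label{diff}
\int_\T U_t^*\,\frac{\Gamma_k(g+\ep_kv_k)-\Gamma_k(g)}{\ep_k}\dd t=z^0\phi_k+o(1)\qquad\text{in }L^2 .
\end{equation}

\smallskip
\noindent{\it Step 4: $\phi\ne0$.} The real derivative of $\Gamma_\delta$ at $\zeta$ is symmetric. Its largest eigenvalue is $(1+2\delta)\ell_\delta(|\zeta|^2)+2$, which increases with $|\zeta|$. For small $\delta$,
\[
(1+2\delta)\ell_\delta(s)+2\le z^0-1+Cs^{2/d}\qquad(s\ge0).
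\]
Indeed, for $s\le e^{z^0-4}$ this follows from monotonicity and $\ell_\delta\to\log$. For larger $s$ it follows from $\ell_\delta\le\ell_{2/d}$. Pair \eqref{diff} with $\phi_k$, take real parts, and apply the mean value theorem on the segment from $g$ to $u_k$. We get
\[
z^0+o(1)\le z^0-1+C\langle K_{V_k}\phi_k,\phi_k\rangle,\qquad V_k=g^{4/d}+|u_k|^{4/d}.
\]
By \eqref{St}, $V_k\to V=2g^{4/d}$ in $L^{1+d/2}(\T\times\R^d)$. By Lemma \ref{weights}(a), $K_{V_k}\to K_V$ in norm and $K_V$ is compact. Hence $C\langle K_V\phi,\phi\rangle\ge1$.

\smallskip
\noindent{\it Step 5: $\phi=0$.} We have $\Gamma_\delta(g\zeta)=g\zeta\,\ell_\delta(g^2)+g^{1+2\delta}\Gamma_\delta(\zeta)$. For $\delta\le1/8$ we also have $|\Gamma_\delta(1+\zeta)-2\re\zeta|\le C|\zeta|^{3/2}$ on $\C$. Thus
\[
\frac{\Gamma_k(g+\ep_kv_k)-\Gamma_k(g)}{\ep_k}=\ell_{\delta_k}(g^2)v_k+2g^{2\delta_k}\re v_k+O\big(\ep_k^{1/2}g^{-1/2}|v_k|^{3/2}\big).
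\]
Pair \eqref{diff} with a Hermite function $\psi$ of degree $m\ge2$. The error term contributes $O(\ep_k^{1/2}\|g^{-1/2}\psi\|_4)$, which tends to zero. Since $\log g^2-z^0=\frac d2-|x|^2$, in the limit we obtain, with $v=U_t\phi$,
\[
\int_\T\big\langle(\tfrac d2-|x|^2)v+v+\overline v,\ e^{-imt}\psi\big\rangle\dd t=0 .
\]
The term $\overline v$ contains only the frequencies $e^{ilt}$ with $l\ge0$, so it contributes nothing. By \eqref{rot}, $\int_\T U_t^*(\frac d2-|x|^2)U_t\dd t=-N$. Therefore $(1-m)\langle\phi,\psi\rangle=0$. So $\phi$ is orthogonal to all Hermite functions of degree at least two. Those of degree zero and one lie in $\mathcal T$. Hence $\phi=0$, contradicting Step 4.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{entropic}]
For $n=|e^{it\Delta}f|^2$, Jensen's inequality gives
\[
\exp\big(-\tfrac2dS(n)\big)\le\Big(\int n^{1+\delta}\Big)^{2/\theta}=\|e^{it\Delta}f\|_p^q .
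\]
By Theorem \ref{main}, for small $\delta$ the time integral is at most $C(p,d)^q=\frac12(1+\delta)^{-1/\delta}$. Let $\delta\to0$. For $f=g$ the integrand is $(\pi e(1+4t^2))^{-1}$, whose integral is $1/(2e)$. The other Gaussians follow by symmetry.
\end{proof}

\subsection{The Part on Exponents Close to the Even Cases}

\begin{proof}[\bf Proof of Theorem \ref{near}]
Let $p_k\to p_0$, and let $f_k$ be normalized maximizers for $p_k$. We must show that $f_k$ is a Gaussian for large $k$, and we may pass to subsequences. Let $A_p(f)$ denote the left side of \eqref{St}. H\"older's inequality between $p_0$ and $p_0\pm\frac12$ gives
\[
C(p_k,d)\le A_{p_k}(f_k)\le C^{o(1)}A_{p_0}(f_k)^{1-o(1)} .
\]
Since Conjecture \ref{conj} holds at $p_0$, the sequence $f_k$ is maximizing for $p_0$. By (B), $f_k\to g$ after applying symmetries. As in Step 2 above, we may assume that $f_k=c_k(g+h_k)$ with $h_k\perp\mathcal T$ and $h_k\to0$.

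The functional $\mathcal D_p=C(p,d)^q\|\cdot\|_2^q-A_p^q$ vanishes to first order at $g$. By \cite[Theorem 1.5]{GNO}, its Hessian at $g$ is coercive on $\mathcal T^\perp$ for $2<p<\rho_d$, with an explicit constant that is continuous in $p$. Near $p_0$ we have $p,q>3$. So H\"older's inequality and \eqref{St} bound the third derivative of $\mathcal D_p$ near $g$, uniformly in $p$. Hence
\[
0\ge\mathcal D_{p_k}(g+h_k)\ge c\|h_k\|_2^2-C\|h_k\|_2^3
\]
with $c>0$ independent of $k$, and $h_k=0$ for large $k$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{stable}]
Let $\|f\|_2=1$. Within some fixed distance of the Gaussians, the estimate is \cite[Theorem 1.2(a)]{GNO}. At greater distance, (B) and the characterization of maximizers show that the deficit is bounded below by a positive constant. The distance itself is at most one.
\end{proof}

\subsection{The Laguerre Polynomials Part}

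\begin{proof}[\bf Proof of Theorem \ref{five}]
Let $(p,q,d)=(10/3,2,5)$. All decimals below are exact. Under $g^2\dd x$, the variable $s=|x|^2$ has law $\mathrm d\nu=s^{3/2}e^{-s}\dd s/\Gamma(5/2)$. The multiples $P_j=j!\,L_j^{(3/2)}$ of the Laguerre polynomials are orthogonal in $L^2(\nu)$, and $P_j(|x|^2)g$ is an eigenfunction of $N$ with eigenvalue $2j$. Explicitly, $P_0=1$ and
\begin{align*}
P_1&=2.5-s,&\|P_1\|^2&=2.5,\\
P_2&=8.75-7s+s^2,&\|P_2\|^2&=17.5,\\
P_3&=39.375-47.25s+13.5s^2-s^3,&\|P_3\|^2&=236.25,\\
P_4&=216.5625-346.5s+148.5s^2-22s^3+s^4,&\|P_4\|^2&=5197.5 .
\end{align*}
The direction $P_2(|x|^2)g$ is the degenerate direction of the Hessian found in \cite{GNO}. We add its second harmonic in time and set
\[
f_\ep=\Big(1+\ep P_2(|x|^2)+\frac{\ep^2}3P_4(|x|^2)\Big)g,\qquad\|f_\ep\|_2^2=1+17.5\,\ep^2+577.5\,\ep^4 .
\]
With $\tau=-4t$, a change of variables gives
\[
Y(\tau):=\frac{\|U_tf_\ep\|_p^p}{\|g\|_p^p}=\int_0^\infty\Big|1+\ep e^{i\tau}P_2\big(\tfrac{3s}5\big)+\frac{\ep^2}3e^{2i\tau}P_4\big(\tfrac{3s}5\big)\Big|^{10/3}\dd\nu(s),
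\]
and $F(f_\ep)/F(g)=\int_\T Y^{3/5}\dd\tau$.

Let $c>0$ be small. The range $s>c|\ep|^{-1/2}$ contributes less than any power of $\ep$. On the remaining range, the expression inside the modulus is within $1/2$ of $1$, and we may expand its $5/3$-th power as $\sum_j\ep^je^{ij\tau}c_j(s)$. The $c_j$ are real polynomials, $c_0=1$, and
\begin{align*}
c_1&=\tfrac53P_2\big(\tfrac{3s}5\big)=\tfrac53\,(1.4+1.68P_1+0.36P_2),\\
c_2&=\tfrac59(P_2^2+P_4)\big(\tfrac{3s}5\big)\\
&=\tfrac59\,(16.828+17.2032P_1+10.9152P_2+2.0736P_3+0.2592P_4).
\end{align*}
Thus $Y=\sum_{j+l\le4}\ep^{j+l}e^{i(j-l)\tau}y_{jl}+O(|\ep|^5)$, where $y_{jl}=\int c_jc_l\dd\nu$. Orthogonality gives
\[
y_{10}=\frac73,\quad y_{11}=\frac{282.1}9,\quad y_{20}=\frac{84.14}9,\quad y_{21}=\frac{4114.46}{27},\quad y_{22}=\frac{111826.4644}{81}.
\]
Let $M_j=\int_\T(Y-1)^j\dd\tau$. Up to errors $O(|\ep|^5)$,
\begin{align*}
M_1&=y_{11}\ep^2+y_{22}\ep^4,&
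M_2&=2y_{10}^2\ep^2+(4y_{10}y_{21}+y_{11}^2+2y_{20}^2)\ep^4,\\
M_3&=6y_{10}^2(y_{11}+y_{20})\ep^4,&
M_4&=6y_{10}^4\ep^4 .
\end{align*}
By the binomial series,
\begin{align*}
\frac{F(f_\ep)}{F(g)}&=1+\tfrac35M_1-\tfrac3{25}M_2+\tfrac7{125}M_3-\tfrac{21}{625}M_4+O(|\ep|^5)\\
&=1+17.5\,\ep^2+587.262816\,\ep^4+O(|\ep|^5)\\
&=\|f_\ep\|_2^2+9.762816\,\ep^4+O(|\ep|^5).
\end{align*}
So $f_\ep$ has a larger ratio in \eqref{St} than $g$ for all small $\ep\neq0$. This proves the first assertion.

Fix one such $\ep$. By \eqref{F} and dominated convergence, the ratios of $f_\ep$ and $g$ are continuous in $p$. The strict inequality therefore persists for $p$ slightly below $10/3$. For these $p$, Gaussians are stable local maximizers by \cite[Theorem 1.2(a)]{GNO}.
\end{proof}

\section{Appendix}

We prove the statement about equality in (C), by a doubling argument of the kind used in \cite{Li,OP}. Let $f\in\Sigma$ attain equality, and put
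\[
G_0(x,y)=f\Big(\frac{x+y}{\sqrt2}\Big)\,g\Big(\frac{x-y}{\sqrt2}\Big).
\]
Let $G_1(\xi,y)$ be its Fourier transform in $x$, and let $G_2(\xi,\eta)$ be its full Fourier transform. Define
\[
\alpha(\xi)=\int|G_1|^2\dd y=\int|G_2|^2\dd\eta,\qquad\beta(y)=\int|G_1|^2\dd\xi=\int|G_0|^2\dd x .
\]
Up to scaling, $\alpha$ and $\beta$ are the convolutions of $|\widehat f|^2$ and $|f|^2$ with $g^2$. So they are smooth and positive. All entropies below are finite, since each $G_j$ belongs to $\Sigma(\R^{2d})$.

Apply the inequality in (C) to the normalized slices $G_0(\cdot,y)$ and $G_1(\xi,\cdot)$, and integrate against $\beta$ and $\alpha$ respectively. This gives
\begin{align*}
S(|G_0|^2)+S(|G_1|^2)-2S(\beta)&\ge d\log(\pi e),\\
S(|G_1|^2)+S(|G_2|^2)-2S(\alpha)&\ge d\log(\pi e).
\end{align*}
Both $f$ and $g$ attain equality in (C), so $S(|G_0|^2)+S(|G_2|^2)=2d\log(\pi e)$. Adding the two inequalities, we get $S(|G_1|^2)\ge S(\alpha)+S(\beta)$. This is the case of equality in the subadditivity of entropy. Hence $|G_1(\xi,y)|^2=\alpha(\xi)\beta(y)$.

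On the other hand, a change of variables shows that
\[
|G_1(\xi,y)|=c\,e^{-|y|^2}|L(y-i\xi)|,\qquad L(z)=\int f(s)e^{-|s|^2/2}e^{\sqrt2\,s\cdot z}\dd s .
\]
So the entire function $L$ has no zeros, and $\log|L(y-i\xi)|=A(\xi)+B(y)$ for smooth functions $A$ and $B$. Since $\log|L|$ is pluriharmonic, $\nabla^2A(\xi)+\nabla^2B(y)=0$ for all $\xi$ and $y$. Both Hessians are therefore constant, and $\log L$ is a quadratic polynomial. Fourier inversion on the imaginary subspace shows that $fe^{-|s|^2/2}$, and hence $f$, is the exponential of a quadratic polynomial.

\end{document}
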